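\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,mathtools}
\usepackage{a4wide}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\mer}{\mathsf{m}}
\newcommand{\lon}{\mathsf{l}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{question}{Question}

\begin{document}

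\title{Spectral flow and cone angles in positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For hyperbolic links in the $3$-sphere and arbitrary real cone angles below $\pi$ it is shown that a singular metric of positive scalar curvature exists if and only if there is one of constant curvature $1$ with the same angles.
The proof follows the two flat Killing connections of a spherical cone manifold through its collapse to a Euclidean one and computes the spectral flow of the resulting loop of twisted Dirac operators.
We obtain cone versions of Hamilton's theorem and of Geroch's conjecture, the classification of all knots which admit positive scalar curvature with a given cone angle below $\pi$, and the full range of admissible cone angles for two-bridge knots and for torus knots.
\end{abstract}


\maketitle

\section{Introduction}

By the work of Schoen and Yau, Gromov and Lawson, and Perelman, a closed irreducible orientable $3$-manifold has a metric of positive scalar curvature only if it has one of constant curvature $1$.
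The orbifold theorem \cite{BLP} and the Ricci flow on orbifolds \cite{KL} extend this to metrics with cone angles $2\pi/m$ along a link.
For other cone angles one has neither a smooth covering nor a Ricci flow with surgery.
To our knowledge, the problem of deciding which real cone angles along a given link are compatible with positive scalar curvature has remained open, even for two-bridge knots.

We solve it for hyperbolic links and cone angles below $\pi$.
The singular metrics in question are called edge metrics, see Definition~\ref{def.edge}.

\begin{maintheorem}
Let $M$ be a closed connected oriented $3$-manifold in which every embedded $2$-sphere separates.
Let $L\subset M$ be a link with $k\ge1$ components and hyperbolic complement, and let $\alpha\in(0,\pi)^k$.
Then the following are equivalent:
\begin{enumerate}[(i)]
\item $(M,L)$ has an edge metric with cone angles $\alpha$ and $\scal>0$.
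\item $(M,L)$ has a spherical cone structure with cone angles $\alpha$.
\end{enumerate}
If these conditions fail, then every edge metric with cone angles $\alpha$ and $\scal\ge0$ is flat.
\end{maintheorem}

For knots in $S^3$ we also remove the hyperbolicity assumption (Theorem~\ref{thm.knots}).

The heart of the matter is that Euclidean cone metrics are extremal for scalar curvature (Theorem~\ref{thm.Geroch}).
This belongs to a second open problem.
Goette and Semmelmann \cite{GS} proved extremality for metrics with nonnegative curvature operator on manifolds with nonzero Euler characteristic, and Gromov \cite{Gr} conjectured that the hypothesis on the Euler characteristic is superfluous.
Euclidean cone metrics with angles at most $2\pi$ are the polyhedral counterparts of such metrics.
In odd dimensions there are results based on a mod~$2$ index in dimension $4n+1$ \cite{GS,Go}, and results for convex hypersurfaces and their products \cite{LSW,BZ,LZ,FSS}.
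The rigidity theorems for convex polytopes \cite{Br,WXY} concern the closest flat analogue.
We do not settle Gromov's conjecture for smooth metrics, and we treat cone angles above $\pi$ only in special cases.

Our starting point is B\"ar's proof of his estimate for the first Dirac eigenvalue in terms of the hyperspherical radius \cite{B}, which builds on \cite{LSW} and is in the spirit of Vafa and Witten \cite{VW}.
The spinor bundle of an odd-dimensional round sphere has two flat connections, given by the two kinds of Killing spinors.
Joining them produces a loop of twisted Dirac operators with nonzero spectral flow and hence a harmonic spinor.
Along the way the connections have curvature, and this is why a Lipschitz constant enters.

A spherical cone $3$-manifold also has two flat Killing connections, and here we can join them differently.
We decrease the cone angles until the manifold collapses to a point with Euclidean rescaled limit.
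At that moment the two connections meet.
Along this path all curvature is concentrated on the link, where the angle defect pays for it exactly, so that no Lipschitz condition is left.
The deformations we need are supplied by the work of Heusener, Porti and Weiss.

Section~\ref{sec.edge} introduces edge metrics and Section~\ref{sec.applications} draws some consequences of the main theorem.
Section~\ref{sec.twists} contains the spectral flow obstruction, which is valid for all cone angles up to $2\pi$.
The main theorem is proved in Section~\ref{sec.proof}.
In Section~\ref{sec.general} we pass to maps of nonzero degree and to knots which are not hyperbolic.
Some questions are collected in Section~\ref{sec.conclusion}.

\section{Edge metrics}
\label{sec.edge}

All $3$-manifolds are closed, connected and oriented unless stated otherwise.

\begin{definition}\label{def.edge}
Let $L=L_1\cup\dots\cup L_k$ be a link in $M$ and let $\alpha\in(0,2\pi]^k$.
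An \emph{edge metric} on $(M,L)$ with cone angles $\alpha$ is a smooth Riemannian metric $g$ on $M\setminus L$ with the following property.
Each $L_j$ has a tubular neighborhood with positively oriented cylindrical coordinates $(r,\theta,z)$, where $\theta,z\in\R/2\pi\Z$, in which
\begin{equation}
g = dr^2 + c_j^2r^2\vartheta_j^2 + \sigma_j^2\,dz^2 + h,
\qquad c_j=\frac{\alpha_j}{2\pi},\qquad \vartheta_j=d\theta+\tau_j\,dz .
\label{eq.edge}
\end{equation}
Here $\sigma_j>0$ and $\tau_j\in\R$ are constants, and $|\nabla^nh|=O(r^{1+\delta-n})$ for $n=0,1,2$ and some $\delta\in(0,1]$.
Norms and derivatives refer to the flat metric $g-h$.
\end{definition}

Compare the edge singularities in \cite{LM}.
Curvature conditions always refer to $M\setminus L$.
We write $\mer_j$ and $\lon_j$ for the meridian and the longitude given by the $\theta$-circle and the $z$-circle.

\begin{example}
Near $L_j$, a spherical cone structure has the form
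\begin{equation}
dr^2 + c_j^2\sin^2(r)\,\vartheta_j^2 + \sigma_j^2\cos^2(r)\,dz^2 .
\label{eq.spherical}
\end{equation}
This is an edge metric with $\scal=6$.
Euclidean and hyperbolic cone structures are edge metrics as well.
\end{example}

\begin{remark}\label{rem.raise}
A spherical cone structure with angles $\alpha$ yields edge metrics with $\scal>0$ for all angles $\beta$ with $\alpha_j\le\beta_j\le2\pi$.
Indeed, replace $dr^2$ in \eqref{eq.spherical} by $w(r)^{-2}dr^2$, where $w$ is nonincreasing, equal to $\beta_j/\alpha_j$ near $0$, and equal to $1$ for $r\ge r_0$ with a small $r_0<\frac\pi4$.
The new scalar curvature is $6w^2-2ww'(\cot r-\tan r)>0$.
\end{remark}

\begin{remark}\label{rem.lambda}
An edge metric is bi-Lipschitz to a smooth metric on $M$, and $\scal=O(r^{\delta-1})$ lies in $L^2$.
Since $H^1(M)$ embeds compactly into $L^4(M)$, the infimum
\[
\lambda(g) := \inf\Big\{\int_M \big(4|du|^2+\scal\cdot u^2\big) \;\Big|\; u\in H^1(M),\ \|u\|_{L^2}=1\Big\}
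\]
is attained.
The maximum principle on the connected manifold $M\setminus L$ shows that $\lambda(g)$ is a simple eigenvalue whose eigenfunction can be taken positive there.
If $\scal\ge0$ and $\scal\not\equiv0$, then $\lambda(g)>0$.
\end{remark}

\begin{remark}\label{rem.cover}
Let $\hat M\to M$ be a finite regular covering which is branched with index $2$ along $L$, and assume $\alpha_j\le\pi$ for all $j$.
Near the branch set the covering has the form $(\theta,z)\mapsto(2\theta+mz,nz)$.
Hence $g$ lifts to an edge metric $\hat g$ with doubled cone angles.
The positive eigenfunction of $\hat g$ is invariant under the deck group, so $\lambda(\hat g)=\lambda(g)$.
The last statement holds for unbranched regular coverings too.
\end{remark}

\section{Applications of the main theorem}
\label{sec.applications}

In this section $M$ and $L$ are as in the main theorem.

\subsection{Hamilton's theorem}
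Positive Ricci curvature implies positive scalar curvature.
We therefore get the following version of Hamilton's theorem \cite{H} in which the cone angles are preserved.

\begin{theorem}
If $(M,L)$ has an edge metric with $\Ric>0$ and cone angles $\alpha\in(0,\pi)^k$, then it has a spherical cone structure with cone angles $\alpha$.
\hfill\qed
\end{theorem}

\subsection{Hyperbolic cone manifolds}
Closed hyperbolic manifolds do not admit positive scalar curvature \cite{GL}.
This persists in the presence of cone angles.

\begin{theorem}\label{thm.hyperbolic}
Suppose that $(M,L)$ has a hyperbolic or Euclidean cone structure with angles $\alpha\in(0,\pi)^k$.
Then it has no edge metric with $\scal>0$ and cone angles $\beta_j\le\alpha_j$.
\end{theorem}

\begin{proof}
Otherwise the main theorem gives a spherical structure with angles $\beta$.
Remark~\ref{rem.raise} and a second application of the main theorem give one with angles $\alpha$.
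But the angles determine the sign of the curvature, by Section~\ref{subsec.orbifold} and Theorem~\ref{thm.PW} below.
\end{proof}

\subsection{Two-bridge knots}
Let $K\subset S^3$ be a hyperbolic two-bridge knot.
Porti \cite{P} showed that there is an angle $\alpha_0(K)\in[\frac{2\pi}{3},\pi)$ such that $(S^3,K)$ has a hyperbolic cone structure for $\alpha<\alpha_0$, a Euclidean one for $\alpha=\alpha_0$, and a spherical one for $\alpha_0<\alpha<2\pi-\alpha_0$.
Theorem~\ref{thm.hyperbolic} and Remark~\ref{rem.raise} yield:

\begin{theorem}
Let $K$ be a hyperbolic two-bridge knot and let $\alpha\in(0,2\pi]$.
Then $(S^3,K)$ has an edge metric with $\scal>0$ and cone angle $\alpha$ if and only if $\alpha>\alpha_0(K)$.
\hfill\qed
\end{theorem}

There is no orbifold angle strictly between $\frac{2\pi}3$ and $\pi$.
So comparison with orbifolds detects this threshold only if $\alpha_0=\frac{2\pi}{3}$, as for the figure-eight knot.

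\section{Spinors with flat twists}
\label{sec.twists}

Throughout this section $L\subset M$ is an arbitrary link and $g$ is an edge metric with cone angles $\alpha\in(0,2\pi]^k$.

We first smooth the metric, much as in \cite{LM}.
Fix a smooth nondecreasing function $\chi_0\colon\R\to[0,1]$ which vanishes on $(-\infty,\frac13]$ and equals $1$ on $[\frac23,\infty)$.
For small $\eps>0$ put $\chi=\chi_0(r/\eps)$ and replace \eqref{eq.edge} by
\[
g_\eps := \frac{c_j^2\,dr^2}{(1-(1-c_j)\chi)^2} + c_j^2r^2\vartheta_j^2 + \sigma_j^2\,dz^2 + \chi_0\big(\tfrac r\eps-1\big)\,h .
\]
This is a smooth metric on $M$ which agrees with $g$ for $r\ge2\eps$.
On the union $T_\eps$ of the tubes $\{r\le\eps\}$ it is locally the product of a line and a surface of revolution.
The derivative of the radius $c_jr$ with respect to arc length is $1-(1-c_j)\chi$.
Therefore
\begin{equation}
\scal_{g_\eps} = 2(1-c_j)\,|d\chi\wedge\vartheta_j| \ge 0 \qquad\text{on } T_\eps .
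\label{eq.scaltube}
\end{equation}
Let $V_\eps$ be the function which vanishes on $T_\eps$ and equals $\scal_{g_\eps}$ elsewhere.

\begin{lemma}\label{lem.smoothing}
If $\lambda(g)>0$ and $\eps$ is small enough, then
\begin{equation}
\int_M\big(4|du|_{g_\eps}^2+V_\eps u^2\big)\,\vol_{g_\eps}>0
\label{eq.positive}
\end{equation}
for all nonzero $u\in H^1(M)$.
In particular, $M$ has a smooth metric of positive scalar curvature.
\end{lemma}

\begin{proof}
The metrics $g_\eps$ are uniformly bi-Lipschitz to $g$.
On $\{r\le2\eps\}$ we have $|V_\eps|\le Cr^{\delta-1}$, so $V_\eps\to\scal_g$ in $L^2$.

Suppose that \eqref{eq.positive} fails for a sequence $\eps_n\to0$ and functions $u_n$ of unit $L^2$-norm with respect to $g$.
For every $\kappa>0$ there is an inequality $\|u\|_{L^4}^2\le\kappa\|du\|_{L^2}^2+C_\kappa\|u\|_{L^2}^2$.
It shows that the $u_n$ are bounded in $H^1$.
A subsequence converges weakly in $H^1$ and strongly in $L^4$ to a function $u$ of unit $L^2$-norm.
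The potential terms converge.
The gradient terms are lower semicontinuous outside any fixed neighborhood of $L$, because $g_{\eps_n}=g$ there for large $n$.
Shrinking the neighborhood gives $\int(4|du|^2+\scal_g\, u^2)\le0$, a contradiction.

Since $\scal_{g_\eps}\ge V_\eps$, the conformal Laplacian of $g_\eps$ is positive.
This proves the last statement.
\end{proof}

Let $\xi=\operatorname{diag}(i,-i)\in\mathfrak{su}(2)$.

\begin{definition}\label{def.loop}
A \emph{loop of representations} of $(M,L)$ consists of a piecewise smooth path of homomorphisms $\rho_s\colon\pi_1(M\setminus L)\to\SU(2)$, $s\in[-1,1]$, together with piecewise smooth functions $a_j(s)\in(-\frac12,\frac12)$, $b_j(s)\in\R$ and $u_j(s)\in\SU(2)$.
We require that
\[
\rho_s(\mer_j)=u_j\exp(2\pi a_j\xi)u_j^{-1},\qquad
\rho_s(\lon_j)=u_j\exp(2\pi b_j\xi)u_j^{-1},
\]
and that $\rho_{-1}=\rho_1$ and $a_j(-1)=a_j(1)$.
The \emph{action} of the loop is
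\[
\Act := \sum_{j=1}^k\int_{-1}^1 a_j\,db_j .
\]
The loop is \emph{subordinate} to $\alpha$ if $4\pi|a_j(s)|\le2\pi-\alpha_j$ for all $j$ and $s$.
\end{definition}

Since $\int a_j\,da_j=0$, the action does not depend on the choice of longitudes.
A loop subordinate to $\alpha$ is also subordinate to all smaller angles.

\begin{remark}\label{rem.SO3}
If $M=S^3$, it suffices to give a piecewise smooth path of representations in $\SO(3)$ which begins and ends at the trivial one and has the following property.
The images of $\mer_j$ and $\lon_j$ are the rotations by $4\pi a_j$ and $4\pi b_j$ about a common oriented axis, where the axis and the angles are piecewise smooth, $|a_j|<\frac12$ and $a_j(\pm1)=0$.

Indeed, subtract a constant from $b_j$ so that $b_j(-1)=0$, and lift the path to $\SU(2)$ starting at the trivial representation.
At $s=1$ the lift is trivial on the meridians.
These normally generate the link group, so the lift is a loop.
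\end{remark}

The next lemma is the obstruction on which everything rests.
The Chern--Weil computation in its proof is the one behind the formula of Kirk and Klassen \cite{KK}.

\begin{lemma}\label{lem.obstruction}
If $(M,L)$ has a loop of representations which is subordinate to $\alpha$ and has nonzero action, then $\lambda(g)\le0$.
\end{lemma}

\begin{proof}
Assume $\lambda(g)>0$ and fix $\eps$ as in Lemma~\ref{lem.smoothing}.
After a reparametrization, the loop is smooth and is stationary near $s=\pm1$.

The representations define an $\SU(2)$-bundle over $[-1,1]\times(M\setminus L)$ with a flat connection along each slice.
Near $L_j$ we trivialize it, smoothly in $s$, so that these connections are $d-(a_j\,d\theta+b_j\,dz)\xi$.
Using these trivializations we extend the bundle over $[-1,1]\times M$.
On $T_\eps$ we replace the flat connections by
\begin{equation}
d-\big(a_j\chi\,\vartheta_j+(b_j-\tau_ja_j)\,dz\big)\,\xi .
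\label{eq.connection}
\end{equation}
This gives a smooth family of smooth connections $A_s$ on $M$.
They are flat outside $T_\eps$ and have curvature $-a_j\,d\chi\wedge\vartheta_j\,\xi$ on $T_\eps$.

The connections $A_{-1}$ and $A_1$ are gauge equivalent.
To see this, take an isomorphism $G$ of the two flat bundles over $M\setminus L$, and consider it near $L_j$ in our trivializations.
It commutes with $\exp(2\pi a_j(1)\xi)$, so it is diagonal unless $a_j(1)=0$.
In either case, the fact that $G$ is parallel implies that it depends only on $z$.
Hence $G$ extends over $L_j$ and intertwines the connections \eqref{eq.connection}.
Gluing by $G$ yields an $\SU(2)$-bundle $E$ over $S^1\times M$.

We compute $c_2(E)$.
Extend the $A_s$ to a connection on $E$ which is given by \eqref{eq.connection} on $[-1,1]\times T_\eps$, and denote its curvature by $F$.
Where the slices are flat, $F$ is divisible by $ds$, so $F\wedge F=0$.
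On $[-1,1]\times T_\eps$ we use $\tr(\xi^2)=-2$ and find
\[
\tr(F\wedge F) = -4a_j\;d\chi\wedge d\theta\wedge d(b_j-\tau_ja_j)\wedge dz .
\]
Since $\int a_j\,da_j=0$, we obtain
\begin{equation}
|c_2(E)| = \frac{1}{8\pi^2}\Big|\int_{S^1\times M}\tr(F\wedge F)\Big| = 2|\Act|\neq0 .
\label{eq.c2}
\end{equation}

Choose a spin structure on $M$ and let $\D_s$ be the Dirac operator of $g_\eps$ twisted with $A_s$.
By \cite{APS}, the spectral flow of this loop of operators is, up to sign, the index of the twisted Dirac operator on $S^1\times M$.
This index is $\pm c_2(E)$.
Hence there are $s$ and $\phi\neq0$ with $\D_s\phi=0$.

The twisting term in the Schr\"odinger--Lichnerowicz formula vanishes outside $T_\eps$.
On $T_\eps$ its operator norm is
\[
|a_j|\,|d\chi\wedge\vartheta_j| \le \tfrac12(1-c_j)\,|d\chi\wedge\vartheta_j| = \tfrac14\scal_{g_\eps},
\]
by subordination and \eqref{eq.scaltube}.
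Together with Kato's inequality this gives
\[
0=\|\D_s\phi\|_{L^2}^2 \ge \int_M\Big(\big|d|\phi|\big|^2+\tfrac14V_\eps|\phi|^2\Big)\vol_{g_\eps},
\]
which contradicts \eqref{eq.positive}.
\end{proof}

\section{Proof of the main theorem}
\label{sec.proof}

Clearly (ii) implies (i).
We will show that (ii) holds as soon as there is an edge metric $g$ with cone angles $\alpha$ and $\lambda(g)>0$.
Let $\OO$ be the orbifold with underlying space $M$ and cone angle $\pi$ along $L$.
We write $\bpi=(\pi,\dots,\pi)$.

\subsection{The orbifold is spherical}
\label{subsec.orbifold}
Every $2$-sphere transverse to $L$ meets $L$ in an even number of points, because it separates.
So $\OO$ has no bad $2$-suborbifolds, and its orientable spherical $2$-suborbifolds meet $L$ in $0$ or $2$ points.
The exterior of $L$ is hyperbolic, so it is irreducible, has incompressible boundary and contains no essential annulus.
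Hence these suborbifolds bound balls which meet $L$ not at all or in an unknotted arc.
Thus $\OO$ is irreducible.

As a consequence of the orbifold theorem, $\OO$ has a finite regular covering by a manifold $N$ \cite{BLP}.
Coverings of irreducible orbifolds are irreducible \cite[Ch.~3]{BMP}.
By Remark~\ref{rem.cover} and Lemma~\ref{lem.smoothing}, $N$ has a metric of positive scalar curvature.
An irreducible $3$-manifold with infinite fundamental group is aspherical, and then it has no such metric \cite[Thm.~8.1]{GL}.
So the fundamental group of $\OO$ is finite, and $\OO$ is spherical by the orbifold theorem.

\subsection{Deformations of cone structures}
A Euclidean cone $3$-manifold is called \emph{almost product} if it is the quotient of the product of a closed Euclidean cone surface and a circle by a finite group of isometries respecting the product structure.
If all its cone angles are below $\pi$, then its regular part is Seifert fibered.
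So this does not occur for hyperbolic links.

The holonomy of a spherical cone structure takes values in $\SO(4)$.
Composing with $\SO(4)\to\SO(3)\times\SO(3)$ gives two representations $\rho^\pm$.
Up to the adjoint map, they are the holonomies of the two Killing connections.
We use the following known results.
Part (a) is due to Heusener and Porti \cite[Appendix~A]{BP}.
Parts (b) and (c) combine the main theorem and the regeneration theorem of Porti and Weiss \cite{PW} with the local rigidity and deformation theorems of Weiss \cite{W1,W2}.

\begin{theorem}[Heusener--Porti, Porti--Weiss, Weiss]\label{thm.PW}
Let $L\subset M$ be a link with $k\ge1$ components and let $\OO$ be the orbifold with cone angle $\pi$ along $L$.
\begin{enumerate}[(a)]
\item
If $M\setminus L$ is hyperbolic and $\OO$ is spherical, then $(M,L)$ has a Euclidean cone structure with all angles below $\pi$.
\item
Suppose that $(M,L)$ has a Euclidean cone structure with all angles below $\pi$ which is not almost product.
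Then every point of $(0,\pi)^k$ is the tuple of angles of a hyperbolic, Euclidean or spherical cone structure, and only one of these types occurs.
The hyperbolic and the spherical tuples form open sets.
All tuples close to $\bpi$ are spherical.
\item
Let $\gamma$ be the tuple of angles of a Euclidean structure as in (b), and let $\rho_0$ be the rotational part of its holonomy.
Then there is a smooth family $X_t$, $0<t\le1$, of spherical cone structures with angles $\gamma(t)=\gamma+t(\bpi-\gamma)$.
In particular, $X_1$ is a spherical structure on $\OO$.
As $t\to0$, the lengths of the singular circles tend to $0$ and, after suitable conjugation, both $\rho_t^+$ and $\rho_t^-$ tend to $\rho_0$.
The path $\rho_s$, $s\in[-1,1]$, defined by $\rho_{\pm t}=\rho^\pm_t$, is piecewise smooth after a reparametrization near $s=0$.
\end{enumerate}
\end{theorem}

\subsection{A loop on the universal covering}
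In the situation of Theorem~\ref{thm.PW}(c), let $S^3\to\OO$ be the universal orbifold covering and let $\tilde L$ be the preimage of $L$.

\begin{lemma}\label{lem.loop}
The pair $(S^3,\tilde L)$ has a loop of representations with nonzero action which is subordinate to the angles $2\gamma_j$ along the components over $L_j$.
\end{lemma}

\begin{proof}
We restrict the path $\rho_s$ to $\pi_1(S^3\setminus\tilde L)$.
The representations $\rho_{\pm1}$ factor through the fundamental group of $\OO$, so their restrictions are trivial.

Regard $S^3$ as the group of unit quaternions.
The isometry $x\mapsto e^{iu}xe^{-iv}$ translates the great circle in $\C$ by $u-v$ and rotates its normal plane by $u+v$.
Its two components in $\SO(3)$ are the rotations by $2u$ and by $2v$ about the axis $i$.
Thus a screw motion with translation length $\ell$ and rotation angle $\omega$ has as components the rotations by $\omega+\ell$ and by $\omega-\ell$.
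We fix the orientation of $S^3$ so that this holds for all positively oriented cylindrical coordinates.

In particular, $\rho_s(\mer_j)$ is the rotation by $\gamma_j(|s|)$ about an oriented axis, and $\rho_s(\lon_j)$ is a rotation about the same axis.
This axis is piecewise smooth in $s$.
At $s=0$ this follows from $0<\gamma_j<\pi$, and elsewhere from the smoothness of the family $X_t$.

Now let $K$ be a component of $\tilde L$ over $L_j$.
In the lift of $X_t$ it has cone angle $2\gamma_j(t)$ and some length $\ell_K(t)>0$.
Its meridian is mapped to the rotation by $4\pi a_K(s)$, where
\[
a_K(s) := \frac{2\gamma_j(|s|)-2\pi}{4\pi} = -\frac{(1-|s|)(\pi-\gamma_j)}{2\pi}.
\]
So $a_K(\pm1)=0$ and $4\pi|a_K|\le2\pi-2\gamma_j$.
Its longitude is mapped to the rotation by $4\pi b_K(s)$ about the same oriented axis, for a piecewise smooth real function $b_K$.
By the description of screw motions, $4\pi(b_K(t)-b_K(-t))$ and $2\ell_K(t)$ are congruent modulo $2\pi$.
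Both are continuous in $t$ and tend to $0$ as $t\to0$.
Hence they are equal.

Remark~\ref{rem.SO3} turns the path into a loop with the required subordination.
Integration by parts gives
\begin{align}
\Act &= -\sum_K\int_{-1}^1 b_K\,da_K
= -\sum_K\int_0^1\big(b_K(t)-b_K(-t)\big)\,a_K'(t)\,dt \notag\\
&= -\frac1{4\pi^2}\sum_K(\pi-\gamma_{j(K)})\int_0^1\ell_K(t)\,dt ,
\label{eq.action}
\end{align}
where $K$ lies over $L_{j(K)}$.
This is negative.
\end{proof}

\subsection{Conclusion of the proof that (i) implies (ii)}
\label{subsec.conclusion}
Let $\lambda(g)>0$.
By Section~\ref{subsec.orbifold} and Theorem~\ref{thm.PW}(a), part (b) of that theorem applies.
Suppose that $\alpha$ is not a spherical tuple.
The segment from $\alpha$ to $\bpi$ ends in spherical tuples, and the spherical and the hyperbolic tuples form disjoint open sets.
So the segment contains a Euclidean tuple $\gamma\in(0,\pi)^k$, and $\alpha_j\le\gamma_j$ for all $j$.

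The lift $\tilde g$ of $g$ to $(S^3,\tilde L)$ has cone angles $2\alpha_j\le2\gamma_j$.
Lemmas~\ref{lem.loop} and~\ref{lem.obstruction} give $\lambda(\tilde g)\le0$.
But $\lambda(\tilde g)=\lambda(g)>0$ by Remark~\ref{rem.cover}.
This contradiction proves (ii).

\subsection{Flatness}
\label{subsec.flat}
If (ii) fails, we have shown that $\lambda\le0$ for all edge metrics with cone angles $\alpha$.
We conclude with the classical perturbation argument of Bourguignon and of Kazdan and Warner.

Let $g$ be such a metric with $\scal\ge0$.
By Remark~\ref{rem.lambda} we have $\scal\equiv0$, so $\lambda(g)=0$ with constant eigenfunction.
Let $\dot g$ be a symmetric $2$-tensor with compact support in $M\setminus L$.
For small $|t|$ the metric $g+t\dot g$ is an edge metric with the same angles.
The simple eigenvalue $\lambda(g+t\dot g)$ is differentiable in $t$ and has a maximum at $t=0$.
Therefore
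\[
0=\frac{d}{dt}\Big|_{t=0}\lambda(g+t\dot g) = -\frac1{\vol(M,g)}\int_M\langle\Ric,\dot g\rangle .
\]
Hence $\Ric=0$, and $g$ is flat because the dimension is $3$.
\hfill\qed

\section{More general links}
\label{sec.general}

Loops of representations can be pulled back, which allows us to compare different links.

\begin{definition}
A \emph{map of links} $f\colon(M,L')\to(X,L)$ is a continuous map $f\colon M\to X$ with $f^{-1}(L)=L'$ which sends small meridians of $L'$ to meridians of $L$ or their inverses, up to homotopy in a punctured tubular neighborhood of $L$.
\end{definition}

\begin{lemma}\label{lem.pullback}
A map of links $f$ pulls back a loop of representations with action $\Act$ to a loop with action $\deg(f)\Act$.
Along a component $K$ of $L'$ with $f(K)\subset L_j$ we have $|a_K|=|a_j|$.
\end{lemma}

\begin{proof}
On the peripheral torus of $K$ we have $f_*\mer_K=e\,\mer_j$ and $f_*\lon_K=m\,\mer_j+n\,\lon_j$ with $e=\pm1$ and $m,n\in\Z$.
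So $a_K=ea_j$ and $b_K=ma_j+nb_j$, and therefore $\int a_K\,db_K=en\int a_j\,db_j$.
The number $en$ is the degree of the map between the peripheral tori.
Its sum over all $K$ with $f(K)\subset L_j$ is $\deg(f)$.
\end{proof}

We can now prove the analogue of Geroch's conjecture, with a Euclidean cone manifold in place of the flat torus.

\begin{theorem}\label{thm.Geroch}
Let $(X,L)$ be a Euclidean cone manifold whose singular set is a nonempty link and whose cone angles are below $\pi$.
Let $f\colon(M,L')\to(X,L)$ be a map of links with $\deg(f)\ne0$.
Let $g$ be an edge metric on $(M,L')$ whose cone angle along each component is at most the cone angle of $X$ along its image.
Then $\lambda(g)\le0$.
If $\scal_g\ge0$, then $g$ is flat.
\end{theorem}

\begin{proof}
The second claim follows from the first as in Section~\ref{subsec.flat}.
For the first claim it suffices to find a finite regular covering $\hat X\to X$, unbranched or branched with index $2$ along $L$, together with a loop of nonzero action which is subordinate to the lifted angles.
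Indeed, pull the covering back by $f$.
Some component $\hat M$ of the pull-back maps to $\hat X$ by a map of links of nonzero degree.
Lemmas~\ref{lem.pullback} and~\ref{lem.obstruction} and Remark~\ref{rem.cover} then give $\lambda(g)\le0$.

If $X$ is not almost product, Lemma~\ref{lem.loop} provides the covering and the loop.

If $X$ is almost product, then its rotational holonomy preserves a line.
A rotation by an angle in $(0,\pi)$ preserves only its axis, so all components of $L$ are parallel to this line.
After passing to an unbranched covering of degree at most $2$, there is a parallel unit $1$-form $\zeta$ in this direction.
It defines a class in $H^1(X;\R)$.
Orient the components of $L$ so that $\zeta(L_j)>0$.
By rational approximation there is $\eta\in H^1(X;\Z)$ with $\eta(L_j)>0$ for all $j$.

Fix a spin structure on $X$ and let $\gamma_j$ be the cone angles.
The flat spinor bundle of $X\setminus L$ has a holonomy representation $\rho$ with values in $\exp(\R\xi)$.
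Smoothing the cones as in Section~\ref{sec.twists} shows that $\rho(\mer_j)=\exp(2\pi a_j\xi)$ with $4\pi a_j=\pm(2\pi-\gamma_j)$, where the sign does not depend on $j$.
The representations $\rho_s=\rho\cdot\exp(2\pi s\,\eta(\cdot)\,\xi)$, $s\in[-1,1]$, form a loop subordinate to $\gamma$.
Its action is $2\sum_ja_j\,\eta(L_j)\ne0$.
\end{proof}

For torus knots the loop can be written down directly, and we get a sharp result for all cone angles.
The arc of representations in the proof is one of those described by Klassen \cite{Kl}.

\begin{theorem}\label{thm.torus}
Let $K\subset S^3$ be the $(p,q)$-torus knot with $2\le p<q$, and let $\alpha\in(0,2\pi]$.
Then $(S^3,K)$ has an edge metric with $\scal>0$ and cone angle $\alpha$ if and only if
\[
\alpha>\alpha_0:=2\pi\Big(1-\frac1p-\frac1q\Big).
\]
\end{theorem}

\begin{proof}
The knot $K$ is a regular fiber of a Seifert fibration of $S^3$ with exceptional fibers of orders $p$ and $q$.
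For $\alpha_0<\alpha<2\pi(1-\frac1p+\frac1q)$ there is a spherical triangle with angles $\frac\pi p$, $\frac\pi q$ and $\frac\alpha2$.
Equip the base of the fibration with the metric of its double.
The Euler number is nonzero, so a connection metric with suitable constant fiber length has constant positive curvature.
This gives a spherical cone structure with angle $\alpha$.
Remark~\ref{rem.raise} covers all larger angles.

For the converse let $h$ be the class of a regular fiber.
It is central in the knot group and equals $\lon\,\mer^{\pm pq}$, where $\lon$ is the null-homologous longitude.
The quotient of the knot group by $h$ is $\langle x,y\mid x^p=y^q=1\rangle$, and the generators can be chosen so that $\mer=xy$.
Send $x$ and $y$ to the rotations by $\frac{2\pi}p$ and $\frac{2\pi}q$ about oriented axes $n_1$ and $n_2$.
Then $\mer$ is sent to the rotation by $4\pi a$, where $a\in(0,\frac12)$ and
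\[
\cos(2\pi a)=\cos\tfrac\pi p\cos\tfrac\pi q-\langle n_1,n_2\rangle\sin\tfrac\pi p\sin\tfrac\pi q .
\]
As $n_2$ turns from $-n_1$ to $n_1$, the number $a$ increases from $a_-=\frac12(\frac1p-\frac1q)$ to $a_+=\frac12(\frac1p+\frac1q)$.
Along this arc $db=\mp pq\,da$, because $h$ is mapped to the identity.

The representations at the two ends of the arc are abelian.
We join each of them to the trivial representation through abelian ones, by scaling the angle of $\mer$ down to $0$.
Along these segments $db=0$.
Remark~\ref{rem.SO3} yields a loop with
\[
|\Act|=\tfrac12\,pq\,(a_+^2-a_-^2)=\tfrac12 .
\]
It is subordinate to $\alpha$ if $4\pi a_+\le2\pi-\alpha$, that is, if $\alpha\le\alpha_0$.
Lemma~\ref{lem.obstruction} finishes the proof.
\end{proof}

Putting everything together, we obtain the classification for knots.

\begin{theorem}\label{thm.knots}
Let $K\subset S^3$ be a knot and let $\alpha\in(0,\pi)$.
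Then $(S^3,K)$ has an edge metric with $\scal>0$ and cone angle $\alpha$ if and only if $(S^3,K')$ has a spherical cone structure with angle $\alpha$ for every prime factor $K'$ of $K$.
\end{theorem}

\begin{proof}
The unknot has a spherical cone structure for every angle, given by \eqref{eq.spherical}.
So let $K$ be nontrivial.

Suppose that the prime factors have spherical structures with angle $\alpha$.
Near a singular point each of them has the form $d\varrho^2+\sin^2(\varrho)\,g_\alpha$, where $g_\alpha$ is the rotationally symmetric metric of curvature $1$ on $S^2$ with two cone points of angle $\alpha$.
Two round $3$-spheres can be joined by a neck $d\varrho^2+\varphi(\varrho)^2g_{S^2}$ of positive scalar curvature \cite{GL0}.
Replacing $g_{S^2}$ by $g_\alpha$ in this neck joins two cone manifolds with positive scalar curvature.
The new singular circle is a geodesic with local rotational symmetry, so \eqref{eq.edge} holds in Fermi coordinates.
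Iterating gives the desired metric on $(S^3,K)$.

Conversely, let $g$ have $\scal>0$ and cone angle $\alpha$, and let $K'$ be a prime factor of $K$.
The double branched covering of $K$ has positive scalar curvature by Lemma~\ref{lem.smoothing}.
It contains the double branched covering of $K'$, which is irreducible, as a connected summand.
By \cite[Thm.~8.1]{GL} the latter has finite fundamental group.
So the orbifold with angle $\pi$ along $K'$ is spherical.

The knot $K'$ is not a satellite.
Otherwise, since $K'$ is prime, it would meet every meridian disc of the companion solid torus at least twice.
The companion torus would then be incompressible in this spherical orbifold, which is impossible.
By Thurston's theorem, $K'$ is hyperbolic or a torus knot.

Pinching the other factors defines a map of links $(S^3,K)\to(S^3,K')$ of degree $1$.
Suppose that $(S^3,K')$ has no spherical structure with angle $\alpha$.
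If $K'$ is hyperbolic, then it has a Euclidean structure with an angle in $[\alpha,\pi)$, as in Section~\ref{subsec.conclusion}.
This contradicts Theorem~\ref{thm.Geroch}.
If $K'$ is a torus knot, then $\alpha\le\alpha_0$ by the first part of the proof of Theorem~\ref{thm.torus}, because $2\pi(1-\frac1p+\frac1q)>\pi$.
The loop from the second part pulls back to $(S^3,K)$ and contradicts Lemma~\ref{lem.obstruction}.
\end{proof}

\section{Concluding remarks and questions}
\label{sec.conclusion}

\subsection{The value of the spectral flow}
By Schl\"afli's formula, the sum in \eqref{eq.action} is the increase of the volume of the lift of $X_t$ between $t=0$ and $t=1$.
This is $\vol(S^3)=2\pi^2$.
So $\Act=-\frac12$, and by \eqref{eq.c2} the spectral flow is $\pm1$, just as for the loop of Killing connections in \cite{B}.
The proof only needed that the lengths $\ell_K$ are positive.

\subsection{Larger angles and vertices}
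Lemma~\ref{lem.obstruction} does not restrict the angles, and Lemma~\ref{lem.loop} already gives extremal Euclidean cone metrics on $(S^3,\tilde L)$ with the doubled angles $2\gamma_j$.
The bound $\pi$ enters through the branched covering and the deformation theory.
Beyond it we do not know whether a suitable loop always exists.

\begin{question}
Does the conclusion of Theorem~\ref{thm.Geroch} hold for all Euclidean cone $3$-manifolds with cone angles at most $2\pi$, including those whose singular set has vertices?
\end{question}

This is the polyhedral form of Gromov's conjecture in dimension $3$.

\subsection{The Yamabe invariant}
The main theorem decides when the Yamabe invariant of $(M,L)$ with prescribed cone angles is positive, but it does not give its value.
For smooth spherical space forms the value is the subject of the recent preprints \cite{Lo,MWYZ}.

\begin{question}
Does a spherical cone structure with angles below $\pi$ maximize the Yamabe constant among all edge metrics with the same angles?
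\end{question}

\begin{thebibliography}{99}

\bibitem{APS}
M.~F. Atiyah, V.~K. Patodi and I.~M. Singer,
\emph{Spectral asymmetry and Riemannian geometry. III},
Math. Proc. Cambridge Philos. Soc. \textbf{79} (1976), 71--99.

\bibitem{B}
C.~B\"ar,
\emph{Dirac eigenvalues and the hyperspherical radius},
arXiv preprint, July 2024.

\bibitem{BZ}
C.~B\"ar and R.~Ziemke,
\emph{Spectral flow and the Atiyah--Patodi--Singer index theorem},
arXiv:2512.04968.

\bibitem{BLP}
M.~Boileau, B.~Leeb and J.~Porti,
\emph{Geometrization of $3$-dimensional orbifolds},
Ann. of Math. (2) \textbf{162} (2005), 195--290.

\bibitem{BMP}
M.~Boileau, S.~Maillot and J.~Porti,
\emph{Three-dimensional orbifolds and their geometric structures},
Panoramas et Synth\`eses \textbf{15}, Soc. Math. France, 2003.

\bibitem{BP}
M.~Boileau and J.~Porti,
\emph{Geometrization of $3$-orbifolds of cyclic type},
Ast\'erisque \textbf{272} (2001).
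Appendix~A, \emph{Limit of hyperbolicity for spherical $3$-orbifolds}, by M.~Heusener and J.~Porti.

\bibitem{Br}
S.~Brendle,
\emph{Scalar curvature rigidity of convex polytopes},
Invent. Math. \textbf{235} (2024), 669--708.

\bibitem{FSS}
G.~Frenck, T.~Schick and L.~Sch\"onlinner,
\emph{Scalar curvature rigidity for products of convex hypersurfaces and even dimensional manifolds},
arXiv:2607.09472.

\bibitem{Go}
S.~Goette,
\emph{Scalar curvature estimates by parallel alternating torsion},
arXiv:0709.4586.

\bibitem{GS}
S.~Goette and U.~Semmelmann,
\emph{Scalar curvature estimates for compact symmetric spaces},
Differential Geom. Appl. \textbf{16} (2002), 65--78.

\bibitem{Gr}
M.~Gromov,
\emph{Four lectures on scalar curvature},
Perspectives in scalar curvature, Vol.~1, World Scientific, 2023, 1--514.

\bibitem{GL0}
M.~Gromov and H.~B. Lawson,
\emph{The classification of simply connected manifolds of positive scalar curvature},
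Ann. of Math. (2) \textbf{111} (1980), 423--434.

\bibitem{GL}
M.~Gromov and H.~B. Lawson,
\emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds},
Publ. Math. IH\'ES \textbf{58} (1983), 83--196.

\bibitem{H}
R.~S. Hamilton,
\emph{Three-manifolds with positive Ricci curvature},
J. Differential Geom. \textbf{17} (1982), 255--306.

\bibitem{KK}
P.~Kirk and E.~Klassen,
\emph{Chern--Simons invariants of $3$-manifolds and representation spaces of knot groups},
Math. Ann. \textbf{287} (1990), 343--367.

\bibitem{Kl}
E.~Klassen,
\emph{Representations of knot groups in $\SU(2)$},
Trans. Amer. Math. Soc. \textbf{326} (1991), 795--828.

\bibitem{KL}
B.~Kleiner and J.~Lott,
\emph{Geometrization of three-dimensional orbifolds via Ricci flow},
Ast\'erisque \textbf{365} (2014), 101--177.

\bibitem{LM}
C.~Li and C.~Mantoulidis,
\emph{Positive scalar curvature with skeleton singularities},
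Math. Ann. \textbf{374} (2019), 99--131.

\bibitem{LSW}
Y.~Li, G.~Su and X.~Wang,
\emph{Spectral flow, Llarull's rigidity theorem in odd dimensions and its generalization},
Sci. China Math. \textbf{67} (2024), 1103--1114.

\bibitem{LZ}
S.~Lockman and R.~Zeidler,
\emph{Scalar curvature rigidity for products of convex hypersurfaces},
arXiv:2606.15710.

\bibitem{Lo}
J.~Loren,
\emph{Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e--Einstein compactness},
arXiv:2610.18793.

\bibitem{MWYZ}
L.~Mazurowski, T.~Wang, X.~Yao and X.~Zhou,
\emph{A Poincar\'e--Einstein Liouville theorem and the Yamabe invariant of lens spaces},
arXiv:2611.08957.

\bibitem{P}
J.~Porti,
\emph{Spherical cone structures on $2$-bridge knots and links},
Kobe J. Math. \textbf{21} (2004), 61--70.

\bibitem{PW}
J.~Porti and H.~Weiss,
\emph{Deforming Euclidean cone $3$-manifolds},
Geom. Topol. \textbf{11} (2007), 1507--1538.

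\bibitem{VW}
C.~Vafa and E.~Witten,
\emph{Eigenvalue inequalities for fermions in gauge theories},
Comm. Math. Phys. \textbf{95} (1984), 257--276.

\bibitem{WXY}
J.~Wang, Z.~Xie and G.~Yu,
\emph{On Gromov's dihedral extremality and rigidity conjectures},
arXiv:2112.01510.

\bibitem{W1}
H.~Weiss,
\emph{Local rigidity of $3$-dimensional cone-manifolds},
J. Differential Geom. \textbf{71} (2005), 437--506.

\bibitem{W2}
H.~Weiss,
\emph{Global rigidity of $3$-dimensional cone-manifolds},
J. Differential Geom. \textbf{76} (2007), 495--523.

\end{thebibliography}

\end{document}
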